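\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bbC{\mathbb{C}}
\newcommand\bbQ{\mathbb{Q}}
\newcommand\bbZ{\mathbb{Z}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\cE{\mathcal{E}}
\newcommand\Mah{\operatorname{M}}
\newcommand\tr{\operatorname{tr}}
\newcommand\tors{\mathrm{tors}}
\newcommand\tor{\operatorname{tor}}
\newcommand\cone{\operatorname{cone}}
\newcommand\vol{\operatorname{vol}}
\newcommand\coker{\operatorname{coker}}
\newcommand\FK{\det\nolimits_{\Gamma}}

\begin{document}

\title[$L^2$-torsion and torsion growth]{$L^2$-torsion forces exponential torsion growth in cubulated hyperbolic groups}
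\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the torsion in the integral homology of finite regular covers when the fundamental group is hyperbolic and cubulated. If the $L^2$-Betti numbers vanish and the $L^2$-torsion does not, we show that a subgroup of finite index has a residual chain of normal subgroups of $p$-power index along which this torsion grows exponentially. This applies to every closed odd dimensional hyperbolic manifold with cubulated fundamental group, arithmetic or not, and it characterizes the integer matrices over such groups whose Fuglede-Kadison determinant exceeds one. A key step is to show that, over any torsion-free hyperbolic group, the Fuglede-Kadison determinant attached to a monodromy depends only on the indices of its periodic orbits.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The $L^2$-torsion is obtained from the Reidemeister torsion by working on the universal cover and trading ordinary determinants for those of Fuglede and Kadison. Let $\Gamma$ be a residually finite group and let $C$ be a \textbf{finite $\bbZ\Gamma$-complex}, that is, a bounded chain complex of finitely generated based free left $\bbZ\Gamma$-modules. The main example is the cellular complex of the universal cover of a finite complex. When $C$ is $L^2$-acyclic, its $L^2$-torsion is
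\begin{equation}
\rho^{(2)}(C)=\sum_j(-1)^{j+1}\log\FK(\partial_j),
\end{equation}
where $\FK$ is the Fuglede-Kadison determinant, see \cite{Luck02}. A subgroup $N\le\Gamma$ of finite index gives a complex $C_N=\bbZ[N\backslash\Gamma]\otimes_{\bbZ\Gamma}C$ of finitely generated abelian groups, and we measure the torsion in its homology by
\begin{equation}
\tor(C,N)=\sum_j\log|H_j(C_N)_{\tors}|.
\end{equation}

A \textbf{residual chain} in $\Gamma$ is a decreasing sequence of normal subgroups $\Gamma_i$ of finite index with trivial intersection. By a theorem of L\"uck \cite{Luck94}, the normalized Betti numbers along such a chain converge to the $L^2$-Betti numbers. For the complex of an $L^2$-acyclic closed aspherical manifold, L\"uck \cite{Luck13} conjectured that likewise
\begin{equation}
\lim_{i\to\infty}\sum_j(-1)^j\frac{\log|H_j(C_{\Gamma_i})_{\tors}|}{[\Gamma:\Gamma_i]}=\rho^{(2)}(C).
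\label{conj}
\end{equation}
Bergeron and Venkatesh \cite{BV} made a corresponding conjecture for congruence towers of arithmetic manifolds, and proved its analogue for strongly acyclic coefficients, where a uniform spectral gap is available. With trivial coefficients on an odd dimensional hyperbolic manifold there is no such gap, and small eigenvalues could in principle absorb the whole determinant. The first question raised by \eqref{conj} is therefore a qualitative one: if $\rho^{(2)}(C)\neq0$, does the torsion grow exponentially along at least one residual chain?

Most of what is known goes in the opposite direction. L\^e \cite{Le18} proved the upper bound predicted by \eqref{conj} for $3$-manifolds, and there are many vanishing theorems, for instance \cite{ABFG}. Guo \cite{Guo} recently found cofinal towers of hyperbolic link complements with no torsion at all, and Kammeyer \cite{Kammeyer} disproved the general approximation conjecture for determinants. As for lower bounds, Liu \cite{Liu19} obtained exponential growth for closed hyperbolic $3$-manifolds, and Ascari and Fruchter \cite{AF} for hyperbolic graphs of free groups with cyclic edge groups, but along chains of subgroups that are not normal. Avramidi, Okun and Schreve \cite{AOS} found right-angled Artin groups with exponential growth along residual chains. In their examples the torsion comes from an excess of homology modulo a prime.

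In this paper we answer the question positively, up to finite index, for every hyperbolic group that is \textbf{cubulated}, meaning that it acts properly and cocompactly on a CAT(0) cube complex.

\begin{Theorem}\label{main}
Let $\Gamma$ be a cubulated hyperbolic group and let $C$ be an $L^2$-acyclic finite $\bbZ\Gamma$-complex with $\rho^{(2)}(C)\ne0$. There are a subgroup $\Gamma_0\le\Gamma$ of finite index and a constant $c>0$ with the following property. For all but finitely many primes $p$, the group $\Gamma_0$ has a residual chain of normal subgroups $\Gamma_i$ of $p$-power index such that
$$
\tor(C,\Gamma_i)\ge c\,[\Gamma_0:\Gamma_i]\qquad\text{for all } i\ge1.
$$
\end{Theorem}

In particular, a torsion-free cubulated hyperbolic group which is $L^2$-acyclic and has non-zero $L^2$-torsion virtually has exponential torsion growth in integral homology along some residual chain. For manifolds this gives the following.

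\begin{Corollary}\label{mfd}
Let $M$ be a closed hyperbolic manifold of odd dimension at least three with cubulated fundamental group. Then $M$ has a finite cover $M_0$ with a tower of finite regular covers $M_i\to M_0$, whose injectivity radii tend to infinity, such that for some degree $j$,
$$
\liminf_{i\to\infty}\frac{\log|H_j(M_i;\bbZ)_{\tors}|}{\vol(M_i)}>0 .
$$
\end{Corollary}

\begin{Remark}
The hypothesis of Corollary~\ref{mfd} holds for all closed hyperbolic $3$-manifolds \cite{BW} and, in every dimension, for the closed arithmetic manifolds of simplest type \cite{BHW}. By Wise's hierarchy theorem \cite{Wise}, it then holds as well for the closed non-arithmetic manifolds of Gromov and Piatetski-Shapiro \cite{GPS}.
\end{Remark}

\begin{Remark}
We do not prove \eqref{conj}. The chains are constructed for the purpose, the constant $c$ is not the conjectured one, and the argument does not identify the degree in which the growth takes place.
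\end{Remark}

\begin{Remark}
For a single square matrix the converse of Theorem~\ref{main} also holds, see Corollary~\ref{matrix} below.
\end{Remark}

Our strategy avoids estimating small eigenvalues. By a theorem of Kielak \cite{Kielak}, the complex $\bbQ\otimes C$ is virtually the mapping torus of a chain map $T$. As in Nielsen theory \cite{Jiang}, the periodic orbits of $T$ have indices, labelled by conjugacy classes of $\Gamma$. We show in Theorem~\ref{invariance} that these indices determine the $L^2$-torsion of the mapping torus. This uses hyperbolicity, but neither cubulation nor residual finiteness. It leads to a dichotomy in the spirit of Kronecker's theorem: if the mapping torus has non-zero $L^2$-torsion, then either one orbit has a multiplier that is not a root of unity, or there is a free semigroup of orbits whose indices are known exactly.

Using a hyperplane of the cube complex, we then find a cohomology class on a finite cover that singles out these orbits. They thereby form a face of the Newton polytope of an Alexander polynomial, and the Mahler measure of a face is a lower bound for that of the whole polynomial. The use of extremal homology directions in the sense of Fried \cite{Fried} on finite covers comes from the work of Hadari \cite{Hadari} and Liu \cite{Liu20}, who produced in this way a homological eigenvalue off the unit circle. Here the face is defined over a free retract, which makes it possible to get a bound linear in the degree of the cover.

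The paper is organized as follows. In \S~\ref{s.alex}, we construct the monodromy and relate torsion growth to Alexander polynomials. The periodic index and the dichotomy are the subject of \S~\ref{s.index}. The cohomology class is constructed in \S~\ref{s.iso} and used in \S~\ref{s.lower} to bound Mahler measures from below. The main results are deduced in \S~\ref{s.growth}.

\numberwithin{equation}{section}

\section{Monodromy and Alexander polynomials}\label{s.alex}

\subsection{Mahler measures}

By a \textbf{place} $v$ we mean an embedding of $\Qbar$ in $\bbC$ or in some $\Qbar_l$, with the induced absolute value $|\cdot|_v$. Let $f$ be a non-zero Laurent polynomial over $\Qbar$ in several variables. If $v$ is archimedean, $\Mah_v(f)$ is the mean of $\log|f|_v$ over the unit torus. Otherwise it is the logarithm of the largest absolute value of a coefficient of $f$. For rational coefficients we write $\Mah$ for the archimedean measure.

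In all cases $\Mah_v(ff')=\Mah_v(f)+\Mah_v(f')$. Moreover,
\begin{equation}
\Mah_v(f)\ge\Mah_v(f_0)
\label{face}
\end{equation}
whenever $f_0$ is the coefficient of the lowest or of the highest power of one of the variables. At an archimedean place this is Jensen's formula. We call $f$ \textbf{normalized} if it is a polynomial in the variable $t$ which equals $1$ at $t=0$. By \eqref{face}, normalized polynomials satisfy $\Mah_v(f)\ge0$.

\subsection{The monodromy}

Let $\phi:\Gamma\to\bbZ$ be an epimorphism. For a matrix $T$ over $\bbC\Gamma$, write $T=\sum_\gamma T[\gamma]\gamma$ with complex matrices $T[\gamma]$.

\begin{definition}
A \textbf{forward matrix} is a square matrix $T$ over $\bbC\Gamma$ supported in $\phi^{-1}(1)$. For such a matrix we set $\cE(T)=\log\FK(1-T)$.
\end{definition}

Take for a moment the convention that a non-injective operator has determinant zero. The function $\zeta\mapsto\log\FK(1-\zeta T)$ is then subharmonic \cite{Brown} and vanishes at $0$. It is also rotation invariant, since $\gamma\mapsto\zeta^{\phi(\gamma)}\gamma$ is a trace preserving automorphism when $|\zeta|=1$. Hence $\cE(T)\ge0$ and $1-T$ is injective. In particular $\cE$ is additive over the diagonal blocks of a block triangular forward matrix \cite[Theorem~3.14]{Luck02}.

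Restricting to a subgroup of finite index preserves $L^2$-acyclicity and multiplies the $L^2$-torsion by the index, so we may do so freely in proving Theorem~\ref{main}.

\begin{lemma}\label{reduction}
Let $\Gamma$ be an infinite cubulated hyperbolic group and $C$ an $L^2$-acyclic finite $\bbZ\Gamma$-complex. After replacing $\Gamma$ by a subgroup of finite index, the following hold.
\begin{enumerate}
\item[(i)] $\Gamma$ is the fundamental group of a compact special cube complex. It is torsion-free and residually $p$ for every prime $p$. Each of its quasiconvex subgroups is separable and is a retract of a subgroup of finite index.
\item[(ii)] There are an epimorphism $\phi:\Gamma\to\bbZ$, a bounded complex $F$ of finitely generated based free $\bbQ\Gamma$-modules with differentials over $\bbQ[\ker\phi]$, and a chain map $T:F\to F$ given by forward matrices $T_j$, such that $\bbQ\otimes C$ is chain homotopy equivalent to $\cone(1-T)$.
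\end{enumerate}
\end{lemma}

\begin{proof}
By Agol's theorem \cite{Agol13}, we may assume that $\Gamma$ is the fundamental group of a compact special cube complex. By \cite{HW}, it embeds in a right-angled Artin group and has the stated property for quasiconvex subgroups. Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}, hence residually $p$. This gives (i), which passes to subgroups of finite index.

By \cite{Agol08}, we may also assume that $\Gamma$ is residually finite rationally solvable. For such a group, \cite[Theorem~5.2]{Kielak} asserts that an $L^2$-acyclic finite free $\bbQ\Gamma$-complex, restricted to a suitable subgroup of finite index, is acyclic over the Novikov rings of $\psi$ and of $-\psi$ for all $\psi$ in a non-empty open set of real characters. Pass to this subgroup and let $\phi$ be the primitive positive multiple of a non-zero rational character in that set.

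Acyclicity over both Novikov rings means that $C_\bbQ=\bbQ\otimes C$ is chain homotopy equivalent over $R_0=\bbQ[\ker\phi]$ to a bounded complex $F^0$ of finitely generated projective modules. This is Ranicki's criterion \cite{Ranicki}, in the form given in \cite{HS}. Let $f:C_\bbQ\to F^0$ and $f':F^0\to C_\bbQ$ be inverse equivalences and choose $x\in\phi^{-1}(1)$. There is an exact sequence
$$
0\to\bbQ\Gamma\otimes_{R_0}C_\bbQ\xrightarrow{\,1-\tau\,}\bbQ\Gamma\otimes_{R_0}C_\bbQ\to C_\bbQ\to0,\qquad \tau(\gamma\otimes e)=\gamma x\otimes x^{-1}e .
$$
Thus $C_\bbQ\simeq\cone(1-T)$, where $F=\bbQ\Gamma\otimes_{R_0}F^0$ and $T=(1\otimes f)\tau(1\otimes f')$. Finally, add a complement to each $F^0_j$ to make it free, and extend $T$ and the differential by zero. This adds a contractible summand to the cone, and in an $R_0$-basis of $F^0$ the matrices of $T$ have entries in $xR_0$.
\end{proof}

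\subsection{Cyclic covers}

Assume the conclusions of Lemma~\ref{reduction}. For $N\le\Gamma$ of finite index, set $F_N=\bbQ[N\backslash\Gamma]\otimes_{\bbQ\Gamma}F$ and
$$
\delta_j^N(t)=\det\big(1-tT\mid H_j(F_N)\big).
$$
Let $\gamma\in\Gamma$ act on $\bbZ[N\backslash\Gamma][t^{\pm1}]$ by right translation and multiplication by $t^{\phi(\gamma)}$. The \textbf{Alexander polynomial} $A_j^N$ is the order of the $\bbZ[t^{\pm1}]$-module $H_j(\bbZ[N\backslash\Gamma][t^{\pm1}]\otimes_{\bbZ\Gamma}C)$. Over $\bbQ$ this module becomes the cokernel of the injective map $1-tT$ on $H_j(F_N)[t^{\pm1}]$. Up to a power of $t$, we therefore have
\begin{equation}
A_j^N=a_j^N\,\delta_j^N\qquad\text{with } a^N_j\in\bbZ\setminus\{0\}.
\label{alex}
\end{equation}

\begin{lemma}\label{cyclic}
For every place $v$, we have $\Mah(A_j^N)\ge\Mah_v(\delta^N_j)$. If $p$ is a prime and $N(k)=\{\gamma\in N\mid\phi(\gamma)\in p^k\phi(N)\}$, then
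$$
\lim_{k\to\infty}p^{-k}\tor(C,N(k))=\sum_j\Mah(A_j^N).
$$
\end{lemma}

\begin{proof}
By \eqref{alex}, $\Mah(A_j^N)=\log|a^N_j|+\Mah(\delta_j^N)$ is a sum of two non-negative terms. If $v$ is not archimedean, integrality of $A^N_j$ gives $\Mah_v(\delta_j^N)\le-\log|a_j^N|_v\le\log|a^N_j|$. This proves the inequality.

For a finite free complex over $\bbZ[t^{\pm1}]$, the logarithm of the order of the torsion in the $j$th homology of the $n$-fold cyclic quotient, divided by $n$, converges to the Mahler measure of the first non-zero Alexander polynomial of $H_j$, see \cite[Theorem~4]{Le14} and also \cite{Raimbault}. Apply this to the infinite cyclic cover of $C_N$ given by $\phi$. If $\phi(N)=e\bbZ$, its polynomials yield the $A_j^N$ under the substitution $t\mapsto t^e$, which does not change Mahler measures.
\end{proof}

The equivalence of Lemma~\ref{reduction} need not be simple, and we have to keep track of the discrepancy. For a matrix $W$ over $\bbQ\Gamma$, let $W_N$ be the rational matrix induced on copies of $\bbQ[N\backslash\Gamma]$.

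\begin{lemma}\label{unit}
There is an invertible matrix $W$ over $\bbQ\Gamma$ such that
$$
\rho^{(2)}(C)=\log\FK W+\sum_j(-1)^j\cE(T_j)
$$
and such that $\sum_j\Mah(A_j^N)\ge\big|\log|\det W_N|\big|$ for every $N\le\Gamma$ of finite index.
\end{lemma}

\begin{proof}
Let $W$ represent the torsion in $K_1(\bbQ\Gamma)$ of an equivalence $\cone(1-T)\to\bbQ\otimes C$. The first formula describes the change of $L^2$-torsion under this equivalence \cite[Theorem~3.35 and Lemma~3.41]{Luck02}. The Reidemeister torsion over $\bbQ(t)$ changes in the same way, and it is the alternating product of the Alexander polynomials \cite[Theorem~4.7]{Turaev}. The determinant of $W$ on copies of $\bbQ[N\backslash\Gamma][t^{\pm1}]$ is a unit of $\bbQ[t^{\pm1}]$, hence equals $\det W_N$ times a power of $t$. Up to sign and a power of $t$, we thus have
$$
\prod_j(A_j^N)^{(-1)^j}=\det W_N\cdot\prod_j(\delta_j^N)^{(-1)^j}.
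$$
By \eqref{alex}, this means that $\log|\det W_N|=\sum_j(-1)^j\log|a_j^N|$, and $0\le\log|a_j^N|\le\Mah(A^N_j)$.
\end{proof}

\section{The periodic index}\label{s.index}

In this section, $\Gamma$ is any torsion-free hyperbolic group, with a word metric $d$ and an epimorphism $\phi:\Gamma\to\bbZ$. Recall that each non-trivial element lies in a unique maximal cyclic subgroup, which is its centralizer and is malnormal.

\subsection{Periodic lines}

Let $\Sigma\subset\phi^{-1}(1)$ be finite and let $\Sigma^+\subset\Gamma$ be the semigroup it generates. A \textbf{$\Sigma$-path} is a sequence $(x_k)$ in $\Gamma$ with $x_k^{-1}x_{k+1}\in\Sigma$. A \textbf{$\Sigma$-line} is a $\Sigma$-path indexed by $\bbZ$ with $\phi(x_k)=k$. If $\phi(g)>0$, a line is \textbf{$g$-periodic} if $x_{k+\phi(g)}=gx_k$ for all $k$. Such a line exists exactly when $g$ is conjugate into $\Sigma^+$.

Since $\phi$ is Lipschitz, $\Sigma$-paths are uniform quasi-geodesics. By the Morse lemma, two of them with the same endpoints, in $\Gamma$ or in $\partial\Gamma$, are at bounded Hausdorff distance. Nearby points have nearby values of $\phi$, so there is $R=R(\Sigma)$ such that
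\begin{equation}
d(x_k,x_k')\le R\quad\text{for all }k
\label{ft}
\end{equation}
for any two finite $\Sigma$-paths with the same endpoints, and for any two $\Sigma$-lines that are periodic under positive powers of the same element. Let $B=B(\Sigma)$ be the set of elements of $\ker\phi$ of length at most $R$.

\begin{definition}
Let $T$ be a forward matrix supported in $\Sigma$ and let $\phi(g)=n>0$. The \textbf{periodic index} of $g$ is
$$
\iota_T(g)=\sum_{(x_k)}\tr\big(T[x_0^{-1}x_1]\cdots T[x_{n-1}^{-1}x_n]\big),
$$
where the sum is over the $g$-periodic $\Sigma$-lines.
\end{definition}

The sum is finite by \eqref{ft}. It does not depend on $\Sigma$ and is unchanged when $g$ is conjugated.

We need two ways of writing the index as a trace. First, let $Y_g$ be the set of points $x_0$ of the $\Sigma$-lines that are periodic under some positive power of $g$. Then $|Y_g|\le|B|$, and every such line satisfies $x_{in}\in g^iY_g$ for all $i$. Cutting lines at these points gives
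\begin{equation}
\iota_T(g^k)=\tr M_g^k\quad(k\ge1),\qquad M_g=\big(T^n[x^{-1}gx']\big)_{x,x'\in Y_g}.
\label{Mg}
\end{equation}
Second, consider the block matrices
$$
\pi_T(s)=\big(T[b^{-1}sb']\big)_{b,b'\in B},\qquad s\in\Sigma .
$$
If $g=s_1\cdots s_n$ with $s_i\in\Sigma$, then by \eqref{ft} each $g$-periodic $\Sigma$-line has $x_i=s_1\cdots s_ib_i$ for $0\le i\le n$, with $b_i\in B$ and $b_n=b_0$. Hence
\begin{equation}
\iota_T(s_1\cdots s_n)=\tr\big(\pi_T(s_1)\cdots\pi_T(s_n)\big).
\label{window}
\end{equation}

\subsection{The index determines the determinant}

We first express the constant function $1$ in terms of indices. The construction combines the automaton recognizing lexicographically least words \cite{Epstein} with Manning's alternating count of periodic points \cite{Manning}.

\begin{lemma}\label{one}
Given $\Sigma$, there are finitely many forward matrices $S_1,S_2,\dots$ such that
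$$
\sum_k(-1)^{k+1}\iota_{S_k}(g)=1\qquad\text{for all }g\in\Sigma^+ .
$$
\end{lemma}

\begin{proof}
Order $\Sigma$, and call a word in $\Sigma$ minimal if it is lexicographically least among the words with the same product. All these words have the same length, and prefixes of minimal words are minimal. For $D\subset B$ and $s\in\Sigma$, put
$$
D\cdot s=B\cap\big(\{s^{-1}bs'\mid b\in D,\ s'\in\Sigma\}\cup\{s^{-1}s'\mid s'\in\Sigma,\ s'<s\}\big).
$$
For a word $w$, the set $\emptyset\cdot w$ records the differences between $w$ and the smaller words of the same length whose paths stay within $R$ of that of $w$ at all times. By \eqref{ft}, $w$ is minimal if and only if $1\notin\emptyset\cdot w$.

Let $I$ be the set of subsets of $B\setminus\{1\}$. Define a forward matrix $S$ indexed by $I$ and supported in $\Sigma$ by $S[s]_{DD'}=1$ if $D'=D\cdot s$, and $S[s]_{DD'}=0$ otherwise. Each minimal word labels a path of states starting at $\emptyset$. Since $D\cdot s$ increases with $D$, every word that labels a path of states is minimal. It follows that all entries of all the matrices $S^n[\gamma]$ are $0$ or $1$.

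Let $g\in\Sigma^+$, put $n=\phi(g)$, and let $M_g$ be the matrix \eqref{Mg} for $S$. Its powers have entries in $\{0,1\}$, so its spectral radius is at most $1$. On the other hand, follow the minimal word for a large power of $g$ from the state $\emptyset$. By \eqref{ft}, its position at time $in$ lies in $g^iB$. The pair formed by the corresponding element of $B$ and the state must repeat, which shows that $\iota_S(g^e)\ge1$ for some $e$. Thus the non-negative integer matrix $M_g$ has spectral radius exactly $1$. By the Perron-Frobenius theorem, $\det(1-M_g)=0$.

Give the pair $(x,D),(x',D')$ of elements of $\Gamma\times I$ the weight $S[x^{-1}x']_{DD'}$. For ordered $k$-element subsets $E,E'$ of $\Gamma\times I$, let $\langle E,E'\rangle$ be the determinant of the matrix of weights. Call $E$ small if its projection to $\Gamma$ has diameter at most $R$ and lies in a level set of $\phi$. Being torsion-free, $\Gamma$ acts freely on the small sets, and there are finitely many orbits. Order the small sets equivariantly, choose representatives at level $0$ for those with $k$ elements, and define a forward matrix indexed by these representatives by
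$$
S_k[s]_{EE'}=\langle E,sE'\rangle .
$$
Then $\iota_{S_k}(g)$ is the sum of $\prod_{i=0}^{n-1}\langle E_i,E_{i+1}\rangle$ over the $g$-periodic sequences of small $k$-element sets $E_i$ at level $i$.

If this product is non-zero for an arbitrary $g$-periodic sequence of $k$-element sets, then the $E_i$ are traced out by $k$ paths which are permuted by $g$. Each of these is periodic under a power of $g$, so the $E_i$ are small and $E_0\subset Y_g\times I$. We may therefore drop the smallness condition and apply the Cauchy-Binet formula, which gives $\iota_{S_k}(g)=\tr\Lambda^kM_g$. The alternating sum in the statement is thus $1-\det(1-M_g)=1$.
\end{proof}

\begin{theorem}\label{invariance}
Let $T_1,\dots,T_r$ be forward matrices and $c_1,\dots,c_r$ real numbers. If $\sum_ic_i\iota_{T_i}(g)=0$ for all $g$ with $\phi(g)>0$, then $\sum_ic_i\cE(T_i)=0$.
\end{theorem}

\begin{proof}
Let $T$ be a forward matrix and $\pi=(\pi(s))$ a family of complex square matrices of the same size, indexed by a set containing the support of $T$. Set
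$$
T\otimes\pi=\sum_s(T[s]\otimes\pi(s))\,s .
$$
View $\pi$ as a representation of the free semigroup on the support of $T$. Then $\cE(T\otimes\pi)$ is additive over the composition factors of $\pi$, and factors with zero action contribute nothing. The characters of the distinct non-zero irreducible representations are linearly independent. Consequently, any real linear relation among the characters of several representations $\pi$ also holds among the numbers $\cE(T\otimes\pi)$.

Let $\Sigma$ contain the supports of the $T_i$ and take the $S_k$ from Lemma~\ref{one}. Let $\Sigma'\supset\Sigma$ contain the supports of the $S_k$, and form the families $\pi_T$ of \eqref{window} with respect to $\Sigma'$ and $B=B(\Sigma')$. We claim that for any $T,T'$ supported in $\Sigma'$,
\begin{equation}
\cE(T\otimes\pi_{T'})=\cE(T'\otimes\pi_T).
\label{symmetry}
\end{equation}
Indeed, the $(b,b')$ block of $T\otimes\pi_{T'}$ is $\sum_s(T[s]\otimes T'[b^{-1}sb'])\,s$. Conjugate by the diagonal matrix whose $b$th block is the group element $b$. With $s'=b^{-1}sb'$, this block becomes
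$$
\sum_{s'}\big(T[bs'(b')^{-1}]\otimes T'[s']\big)\,s'.
$$
After exchanging the tensor factors, this is the $(b^{-1},(b')^{-1})$ block of $T'\otimes\pi_T$. Since $B=B^{-1}$, the claim follows.

By \eqref{window} and Lemma~\ref{one}, the alternating sum of the characters of the $\pi_{S_k}$ agrees with the trivial character on words in $\Sigma$. Together with \eqref{symmetry}, this gives
$$
\cE(T_i)=\sum_k(-1)^{k+1}\cE(T_i\otimes\pi_{S_k})=\sum_k(-1)^{k+1}\cE(S_k\otimes\pi_{T_i}).
$$
By \eqref{window} again, the hypothesis is a linear relation among the characters of the $\pi_{T_i}$. Hence $\sum_ic_i\cE(S_k\otimes\pi_{T_i})=0$ for each $k$, and the result follows.
\end{proof}

\subsection{A dichotomy}

Now let $T_j$ be finitely many forward matrices over $\bbQ\Gamma$ supported in $\Sigma$, and put $\iota=\sum_j(-1)^j\iota_{T_j}$. By \eqref{Mg}, for each $g$ with $\phi(g)>0$ we can write
\begin{equation}
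\iota(g^k)=\sum_{\lambda}d_\lambda\lambda^k\qquad(k\ge1),
\label{mult}
\end{equation}
where $\lambda$ runs over a finite set of non-zero algebraic numbers, the \textbf{multipliers} of $g$. The $d_\lambda$ are non-zero integers, and $\sum|d_\lambda|$ is bounded independently of $g$.

\begin{proposition}\label{dichotomy}
If $\sum_j(-1)^j\cE(T_j)\neq0$, then one of the following holds.
\begin{enumerate}
\item[(a)] Some $g$ has a multiplier that is not a root of unity.
\item[(b)] There are non-commuting $g,h\in\Sigma^+$ such that $\iota(w)=\iota(g^k)$ for every positive word $w$ of length $k$ in $g$ and $h$, and the multipliers of $g$ form a non-empty set of roots of unity.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that (a) fails. By \eqref{mult}, the rational numbers $\iota(g)$ are then bounded algebraic integers, so $\iota$ takes finitely many values.

We first show that the support of $\iota$ meets infinitely many conjugacy classes of maximal cyclic subgroups. If not, choose generators $\gamma_1,\dots,\gamma_r$ of representatives of these classes, with $\phi(\gamma_i)>0$. For $\gamma$ one of them and $\lambda$ a multiplier of $\gamma$, write $\gamma=s_1\cdots s_n$ with $\phi(s_i)=1$. Let $T_{\gamma,\lambda}$ be the $n\times n$ cyclic matrix with successive entries $s_1,\dots,s_{n-1},\lambda s_n$. Its bi-infinite paths correspond to the cosets of $\langle\gamma\rangle$. As $\langle\gamma\rangle$ is malnormal, its index is $\lambda^k$ on the conjugates of $\gamma^k$ and zero elsewhere. By \eqref{mult}, $\iota$ is a linear combination of the indices of these matrices. But
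$$
\cE(T_{\gamma,\lambda})=\log\FK(1-\lambda\gamma)=0,
$$
because $|\lambda|=1$. Theorem~\ref{invariance} then contradicts the hypothesis.

Thus there are infinitely many pairwise non-commuting $g\in\Sigma^+$ with $\iota(g)\ne0$. To each of them attach the function $x\mapsto\iota(xg)$ on $\Sigma^+\cup\{1\}$. By \eqref{window}, these functions lie in a finite dimensional space, so they are determined by their values at finitely many points. Since $\iota$ takes finitely many values, two of our elements, say $g$ and $h$, give the same function. For positive or empty words $w_1,w_2$ in $g$ and $h$, we get
$$
\iota(w_1hw_2)=\iota(w_2w_1h)=\iota(w_2w_1g)=\iota(w_1gw_2).
$$
Replacing the letters $h$ one at a time yields (b).
\end{proof}

\section{Isolating a free semigroup by a cohomology class}\label{s.iso}

Let $\Gamma$ be a hyperbolic group as in Lemma~\ref{reduction}(i), and let $\phi$ and $\Sigma$ be as before. Fix an integer $m\ge1$ and an element $g$ with $\phi(g)>0$. If $m\ge2$, fix also an element $h$ with $\phi(h)>0$ that does not commute with $g$. If $m=1$, all references to $h$ below should be ignored. For a large integer $\ell$, put $\alpha=g^\ell$, $\beta=h^\ell$ and
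\begin{equation}
a_1=\alpha\quad\text{if }m=1,\qquad\qquad a_i=\alpha^i\beta\alpha^{m+1-i}\quad(1\le i\le m)\quad\text{if }m\ge2 .
\label{letters}
\end{equation}
The number $L=\phi(a_i)$ does not depend on $i$.

\begin{theorem}\label{isolation}
For all sufficiently large $\ell$, the $a_i$ freely generate a subgroup $H$, and there are a subgroup $\Gamma_0\supset H$ of finite index in $\Gamma$, a retraction $r:\Gamma_0\to H$ and a homomorphism $\theta:\Gamma_0\to\bbZ$ vanishing on $H$, with the following property. If $\gamma\in\Gamma_0$ has a periodic $\Sigma$-line, then $\theta(\gamma)\ge0$, with equality only if $\gamma$ is conjugate in $\Gamma_0$ to a positive word in the $a_i$.
\end{theorem}

We will take $\theta=\phi-L\sigma$, where $\sigma$ counts crossings of a wall. The proof is in four steps.

\subsection*{Step 1: Choice of a wall}

The group $\Gamma$ acts without inversions on the universal cover of the special cube complex, so $g$ translates along a combinatorial geodesic \cite{Haglund}. Choose a hyperplane crossing this geodesic. Its stabilizer $G$ acts cocompactly on it and preserves its two sides; in particular $G$ is quasiconvex. A geodesic crosses a hyperplane at most once, so $G\cap\langle g\rangle$ is trivial. Hence the fixed points of $g$ in $\partial\Gamma$ lie outside the limit set of $G$.

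Let $\Omega\subset\Gamma$ consist of the elements that send a fixed vertex of the geodesic into the half-space containing its forward end. Then $G\Omega=\Omega$, and $g^k\in\Omega$ and $g^{-k}\notin\Omega$ for large $k$. Moreover, there is $r_0$ such that every edge of the Cayley graph between $\Omega$ and its complement lies within $r_0$ of $G$.

\subsection*{Step 2: A free product}

This step is a ping-pong argument as in \cite{Gitik}. The positive and negative powers of $g$ and of $h$ form four sets that accumulate at four distinct points of $\partial\Gamma$. So there is a constant $\kappa$ bounding the Gromov product $(x|y)_1$ whenever $x$ and $y$ lie in two different ones of these sets, and whenever $x\in G$ and $y\in\langle g\rangle$. By the local-to-global principle for broken geodesics \cite[Chapter~5]{GH}, there are $D_0$ and $K$ such that a concatenation of geodesic segments is a $K$-quasi-geodesic provided that its Gromov products at the corners are at most $\kappa$ and that all its segments, except possibly the first, have length at least $D_0$.

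After increasing $D_0$, we may also assume the following.
\begin{itemize}
\item[$(*)$] Suppose $\gamma$ has a periodic $\Sigma$-line and translates a $K$-quasi-geodesic forward along itself. If $x'\in\Gamma$ follows $x\in\Gamma$ on this quasi-geodesic and $d(x,x')\ge D_0$, then $\phi(x')>\phi(x)$.
\end{itemize}
Indeed, by the Morse lemma, $x$ is uniformly close to a point $x_k$ of the line. Comparing the two forward rays shows that $x'$ is uniformly close to some $x_{k'}$ with $k'\ge k$. If $D_0$ is large then so is $k'-k$, and $\phi(x')-\phi(x)$ differs from $k'-k$ by a bounded amount.

Take $\ell$ so large that $\alpha\in\Omega$, that $\alpha^{-1}\notin\Omega$, and that $\alpha$ and $\beta$ have length greater than both $D_0$ and $K(r_0+K)$. Consider words in the letters $\alpha^{\pm1}$, $\beta^{\pm1}$ and the elements of $G$ of length at least $D_0$. Call such a word \textbf{admissible} if no letter is followed by its inverse and the letters taken from $G$ have only $\alpha^{\pm1}$ as neighbors. Admissible words trace out $K$-quasi-geodesics.

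Expand a non-empty reduced word in the $a_i$ by \eqref{letters} and reduce it. No letter $\beta^{\pm1}$ is cancelled, and the result is an admissible word that begins and ends with $\alpha^{\pm1}$. It begins with $\alpha$ exactly when the original word begins with a positive letter. In particular, $H$ is free on the $a_i$ and quasiconvex.

Let $r:\Gamma'\to H$ be a retraction defined on a subgroup of finite index. Choose $G'\le G\cap\Gamma'$ of finite index in $G$ with no non-trivial element of length less than $D_0$. Then every non-trivial element of $H*G'$ gives a non-empty admissible word. Hence
$$
J=\langle H,G'\rangle\cong H*G',
$$
and $J$ is a quasiconvex subgroup contained in $\Gamma'$.

We can also tell which elements of $J$ lie in $\Omega$. Consider an admissible word beginning with $\alpha^{\pm1}$. Preceded by a geodesic from any point of $G$ to $1$, its path is still a $K$-quasi-geodesic. After the first letter it therefore stays further than $r_0$ from $G$, so it neither enters nor leaves $\Omega$. Since $\Omega$ is $G$-invariant, we obtain the following.
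\begin{itemize}
\item[$(**)$] An element of $J\setminus G'$ lies in $\Omega$ if and only if the first letter $a_i^{\pm1}$ in its normal form is positive.
\end{itemize}

\subsection*{Step 3: The class on the free product}

For any group $Q$ with $J\le Q\le\Gamma$ and for $x,x'\in\Gamma$, set
$$
\sigma_Q(x,x')=\sum_{qG'\in Q/G'}\big(\mathbf 1_{q\Omega}(x')-\mathbf 1_{q\Omega}(x)\big),\qquad
\theta_Q(x,x')=\phi(x')-\phi(x)-L\,\sigma_Q(x,x').
$$
We say that $qG'$ \textbf{cuts} the pair $(x,x')$ if its term is non-zero. In that case $qG'$ comes within a fixed distance of a geodesic from $x$ to $x'$. The number of such cosets is therefore bounded in terms of $d(x,x')$. Both functions are $Q$-invariant and additive along paths. So $\sigma_Q(\gamma)=\sigma_Q(x,\gamma x)$ and $\theta_Q(\gamma)=\theta_Q(x,\gamma x)$ are homomorphisms on $Q$ that do not depend on $x$.

For $\gamma\in J$, the number $\sigma_J(\gamma)$ is the sum of $\mathbf 1_\Omega(q\gamma)-\mathbf 1_\Omega(q)$ over the cosets $G'q$ in $J$. By $(**)$, all terms vanish if $\gamma\in G'$. If $\gamma=a_i$, only $G'$ and $G'a_i^{-1}$ can contribute, and together they give $\mathbf 1_\Omega(a_i)-\mathbf 1_\Omega(a_i^{-1})=1$. Thus
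\begin{equation}
\theta_J=0\ \text{ on }H,\qquad\theta_J=\phi\ \text{ on }G'.
\label{thetaJ}
\end{equation}

\begin{lemma}\label{cycles}
If $\gamma\in J$ has a periodic $\Sigma$-line, then $\theta_J(\gamma)\ge0$, with equality only if $\gamma$ is conjugate in $J$ to a positive word in the $a_i$.
\end{lemma}

\begin{proof}
If $\gamma$ is conjugate in $J$ into $G'$, then $\theta_J(\gamma)=\phi(\gamma)>0$. Otherwise, conjugate it to a cyclically reduced word in the $a_i^{\pm1}$ and the non-trivial elements of $G'$. Expanding and reducing the bi-infinite word $\cdots\gamma\gamma\gamma\cdots$ gives a periodic admissible word, whose path is translated by $\gamma$. By $(*)$, $\phi$ is positive on each of its letters. So $\alpha^{-1}$ and $\beta^{-1}$ do not occur, and hence no $a_i^{-1}$ occurs in $\gamma$. By \eqref{thetaJ}, $\theta_J(\gamma)$ is the sum of the positive values of $\phi$ on the letters of $\gamma$ taken from $G'$. It vanishes only if there are no such letters.
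\end{proof}

\begin{lemma}\label{paths}
There is $D_1>0$ such that $\theta_J(x_0,x_n)>-D_1$ for every $\Sigma$-path $x_0,\dots,x_n$ whose first and last steps are cut by cosets in $J/G'$.
\end{lemma}

\begin{proof}
The endpoints of such a path are uniformly close to $J$. Since $J$ is quasiconvex, so is the whole path. Its points thus lie in a fixed finite set of cosets $Jx$.

Suppose that $x_{k'}=\gamma x_k$ with $k<k'$ and $\gamma\in J$. Then $\gamma$ has a periodic $\Sigma$-line, so $\theta_J(\gamma)\ge0$ by Lemma~\ref{cycles}. Deleting this part of the path and translating the remainder by $\gamma^{-1}$ does not increase $\theta_J$ and introduces no new coset $Jx$. Repeating this, we reach a path of bounded length, on which $\theta_J$ is bounded.
\end{proof}

\subsection*{Step 4: Passing to a subgroup of finite index}

Since $J$ is separable, for any $D_2$ we can choose $\Gamma_0$ of finite index, with $J\le\Gamma_0\le\Gamma'$, whose elements of length at most $D_2$ all lie in $J$. Two cosets in $\Gamma_0/G'$ at distance at most $D_2$ then lie in the same left coset of $J$. We take $D_2$ so large that
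\begin{enumerate}
\item any coset of $G'$ cutting one of the pairs $(1,a_i)$ is within $D_2$ of $1$;
\item any two cosets of $G'$ that cut steps of a $\Sigma$-path with fewer than $D_1$ steps between them are within $D_2$ of each other.
\end{enumerate}
Restrict $r$ to $\Gamma_0$ and put $\theta=\theta_{\Gamma_0}$. By (1) and \eqref{thetaJ}, $\theta$ vanishes on $H$.

Let $\gamma\in\Gamma_0$ have a periodic $\Sigma$-line. Mark the steps of this line that are cut by some coset in $\Gamma_0/G'$. The marking is periodic, and each unmarked step contributes $1$ to $\theta$. In particular, $\theta(\gamma)>0$ if no step is marked. Otherwise, call a maximal run of unmarked steps a gap if it has at least $D_1$ steps.

Suppose first that there is a gap. A period of the line then consists of equally many gaps and intervening blocks, and each block begins and ends with a marked step. By (2), the cosets in $\Gamma_0/G'$ that cut the steps of one block lie in a single coset $qJ$. After translation by $q^{-1}$, the functions $\theta_{\Gamma_0}$ and $\theta_J$ agree along this block. By Lemma~\ref{paths}, the block contributes more than $-D_1$. Each gap contributes at least $D_1$, so $\theta(\gamma)>0$.

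If there is no gap, then by (2) all the cosets cutting steps of the line lie in a single coset $qJ$ with $q\in\Gamma_0$. Since $\gamma$ permutes them, $q^{-1}\gamma q\in J$, and $\theta(\gamma)=\theta_J(q^{-1}\gamma q)$. Lemma~\ref{cycles} now completes the proof of Theorem~\ref{isolation}. \qed

\section{Lower bounds for Mahler measures}\label{s.lower}

\subsection{The polynomial of a directed graph}

Consider a finite connected directed graph with $n$ vertices, each having $m$ incoming and $m$ outgoing edges. Loops and multiple edges are allowed. Attach a variable $z_e$ to each edge $e$, and let $\mathsf A(z)$ be the matrix whose $(x,x')$ entry is the sum of the $z_e$ over the edges from $x$ to $x'$.

\begin{lemma}\label{graph}
The polynomial $P(z)=\det(1-\mathsf A(z))$ is irreducible over $\Qbar$. Moreover, there is an absolute constant $\kappa_0$ such that
$$
\Mah(\det\mathsf A(z))\ge n\big(\tfrac12\log m-\kappa_0\big).
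$$
\end{lemma}

\begin{proof}
The monomials of $P$ correspond to the unions of vertex-disjoint simple directed cycles. Since $P$ has degree at most one in each variable, the two factors in a factorization of $P$ involve disjoint sets of variables. The monomials of $P$ are then exactly the products of a monomial of one factor with a monomial of the other, and both factors have a constant term. The monomial of a simple cycle is divisible by no other non-constant monomial of $P$, so all its variables belong to one factor. Simple cycles that belong to different factors are vertex-disjoint, because their product occurs in $P$. Every edge lies on a simple cycle and the graph is connected, so one of the factors is constant.

By \cite{RTV}, there is an absolute constant $\kappa_1$ such that, for any number of variables and any complex numbers $c_i$,
\begin{equation}
\int\log\Big|\sum_ic_iz_i\Big|\,dz\ge\frac12\log\sum_i|c_i|^2-\kappa_1,
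\label{linear}
\end{equation}
where the integral is the mean over the unit torus. The same holds for vectors $c_i$ in a finite dimensional Hilbert space. Indeed, if $\sum|c_i|^2=1$, then $|\sum c_iz_i|^2$ is a convex combination of squared moduli of scalar linear forms of norm one, and the logarithm is concave.

Now $\det\mathsf A(z)$ is a linear form in the variables of any one row. Apply \eqref{linear} to the rows in turn, using the $L^2$-norm in the variables of the remaining rows. This gives
$$
\Mah(\det\mathsf A)\ge\log\|\det\mathsf A\|_{L^2}-n\kappa_1 .
$$
The non-zero coefficients of $\det\mathsf A$ are $\pm1$, and their number is the permanent of the adjacency matrix. By the van der Waerden inequality \cite{Egorychev,Falikman}, this permanent is at least $m^nn!/n^n\ge(m/e)^n$. We can thus take $\kappa_0=\kappa_1+\frac12$.
\end{proof}

\subsection{The zeta function}

We return to the setting of Lemma~\ref{reduction}. Let $\Sigma$ contain the supports of the $T_j$ and put $\iota=\sum_j(-1)^j\iota_{T_j}$. Let $\Gamma_0\le\Gamma$ have finite index. For $1\ne\gamma\in\Gamma_0$, let $\mu(\gamma)$ be the index of $\langle\gamma\rangle$ in its centralizer in $\Gamma_0$.

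\begin{lemma}\label{zeta}
Let $U$ be a right $\Gamma_0$-module which is free of finite rank over a commutative $\bbQ$-algebra. Then, as power series in $t$,
$$
\det\big(1-tT_j\mid U\otimes_{\bbQ\Gamma_0}F_j\big)=\exp\Big(-\sum_{[\gamma]}\frac{\iota_{T_j}(\gamma)}{\mu(\gamma)}\tr_U(\gamma)\,t^{\phi(\gamma)}\Big),
$$
where $[\gamma]$ runs over the conjugacy classes of $\Gamma_0$ with $\phi(\gamma)>0$.
\end{lemma}

\begin{proof}
The trace of $T_j^n$ is a sum over the $\Gamma_0$-orbits of $\Sigma$-paths $x_0,\dots,x_n$ such that $x_n=\gamma x_0$ for some $\gamma\in\Gamma_0$. The term of such a path is $\tr_U(\gamma)\tr(T_j[x_0^{-1}x_1]\cdots T_j[x_{n-1}^{-1}x_n])$. The orbits belonging to the class $[\gamma]$ correspond to the paths with this very $\gamma$, modulo its centralizer. The centralizer acts freely, and a generator shifts $\phi(x_0)$ by $n/\mu(\gamma)$. For each value of $\phi(x_0)$, the paths correspond bijectively to the $\gamma$-periodic $\Sigma$-lines. Hence $[\gamma]$ contributes $n\,\iota_{T_j}(\gamma)\tr_U(\gamma)/\mu(\gamma)$ to the trace, and the formula follows.
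\end{proof}

\subsection{A bound linear in the index}

\begin{proposition}\label{lower}
Suppose that $\sum_j(-1)^j\cE(T_j)\ne0$. There are a subgroup $\Gamma_0\le\Gamma$ of finite index, a place $v$ and a constant $c_0>0$ such that the following holds for all but finitely many primes $p$. Every normal subgroup $N$ of $p$-power index in $\Gamma_0$ contains another such subgroup $N'$ with
$$
\sum_j\Mah_v(\delta_j^{N'})\ge\frac{c_0}2\,[\Gamma_0:N'].
$$
\end{proposition}

\begin{proof}
\textbf{The choices.} Apply Proposition~\ref{dichotomy}. In case (a), take $m=1$. In case (b), take $m\ge2$ with $\frac12\log m>\kappa_0$ and with $m+2$ prime to the orders of the multipliers of $g$. In both cases, let $\ell$ be a large prime and take $H,\Gamma_0,r,\theta$ from Theorem~\ref{isolation}.

Each $a_i$ is a positive word in $g$ and $h$, of length $\ell$ in case (a) and of length $\ell(m+2)$ in case (b). For $\ell$ large, the corresponding powers of the multipliers of $g$ are distinct. Denote by $\Lambda$ the set of these powers. We then have
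\begin{equation}
\iota(w)=\sum_{\lambda\in\Lambda}d_\lambda\lambda^k\qquad\text{for every positive word $w$ of length $k$ in the }a_i,
\label{onH}
\end{equation}
with non-zero integers $d_\lambda$.

In case (a), some $\lambda_0\in\Lambda$ is not a root of unity. By Kronecker's theorem, there is a place $v$ with $c_0:=\log|\lambda_0|_v>0$. In case (b), take any $\lambda_0\in\Lambda$, an archimedean place $v$, and $c_0=\frac12\log m-\kappa_0$. We exclude the residue characteristic of $v$, if there is one, and the primes $p$ for which a ratio of two distinct elements of $\Lambda$ has $p$-power order.

\smallskip
\textbf{A family of representations.} Replacing $N$ by $N\cap r^{-1}(N\cap H)$, we may assume that $r(N)=N\cap H$. Call this group $H_N$, and put
$$
n=[H:H_N],\qquad \nu=[\Gamma_0:N]/n .
$$
Consider the directed graph with vertex set $H_N\backslash H$ and edges $x\to xa_i$, together with its variables $z_e$ and its polynomial $P$. Its fundamental group is $H_N$, and multiplying the $z_e^{\pm1}$ along a loop defines a character $\chi$ of $H_N$. Let $y$ be one more variable. Let $U$ be the $\Gamma_0$-module over $\bbQ[z^{\pm1},y^{\pm1}]$ induced from the character
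\begin{equation}
\gamma\longmapsto\chi(r(\gamma))\,y^{\theta(\gamma)}
\label{character}
\end{equation}
of $N$. Since $\theta$ is defined on all of $\Gamma_0$, the trace $\tr_U(\gamma)$ is $y^{\theta(\gamma)}$ times an element of $\bbQ[z^{\pm1}]$.

The $\nu$ double cosets in $N\backslash\Gamma_0/H$ have representatives in $\ker r$, and conjugation by these fixes \eqref{character}. As an $H$-module, $U$ is therefore a sum of $\nu$ copies of the module induced from $\chi$. In a suitable basis of each copy, $\sum_ia_i$ acts by $\mathsf A(z)$.

Let $\Delta_j(z,y,t)$ be the determinant of $1-tT$ on the $j$th homology of $U\otimes_{\bbQ\Gamma_0}F$, taken over the field $\bbQ(z,y)$. By Lemma~\ref{zeta} and the inequality $\theta\ge0$ of Theorem~\ref{isolation}, the polynomial $\det(1-tT_j\mid U\otimes_{\bbQ\Gamma_0}F_j)$ has coefficients in $\bbQ[z^{\pm1},y]$. This ring is integrally closed, so the normalized divisor $\Delta_j$ has its coefficients there as well. We can thus define the normalized polynomials $\Delta_j^0=\Delta_j|_{y=0}$.

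\smallskip
\textbf{The face $y=0$.} The alternating product of determinants is the same on a complex and on its homology. Hence Lemma~\ref{zeta} computes $\prod_j\Delta_j^{(-1)^j}$. When we set $y=0$, Theorem~\ref{isolation} shows that only the classes of positive words in the $a_i$ remain.

Because $H$ is a retract of $\Gamma_0$, elements of $H$ that are conjugate in $\Gamma_0$ are conjugate in $H$. For the same reason, an element of $H$ that is a $k$th power in $\Gamma_0$ is a $k$th power in $H$. So the class of a positive word $w$ of length $k$ contains exactly $k/\mu(w)$ positive words. Using \eqref{onH}, we obtain
\begin{equation}
\prod_j(\Delta_j^0)^{(-1)^j}=\exp\Big(-\sum_{k\ge1}\frac{t^{kL}}k\sum_{\lambda\in\Lambda}d_\lambda\lambda^k\,\nu\tr\mathsf A(z)^k\Big)=\prod_{\lambda\in\Lambda}P_\lambda^{\nu d_\lambda},
\label{product}
\end{equation}
where $P_\lambda=P(\lambda t^Lz)$.

The substitution $z\mapsto\lambda t^Lz$ is an automorphism of $\Qbar[z^{\pm1},t^{\pm1}]$. By Lemma~\ref{graph}, each $P_\lambda$ is thus a normalized irreducible element of $\Qbar[z^{\pm1},t]$. They are pairwise distinct. Indeed, an orbit of $a_1$ is a simple cycle whose length is a power $p^e$, and $P_\lambda=P_{\lambda'}$ would force $\lambda^{p^e}=(\lambda')^{p^e}$.

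No cancellation is therefore possible on the right of \eqref{product}, and $P_{\lambda_0}^\nu$ divides $\prod_j\Delta_j^0$ with a normalized quotient. The coefficient of the highest power of $t$ in $P_{\lambda_0}$ is $\pm\lambda_0^n\det\mathsf A(z)$. In case (a), $\det\mathsf A(z)$ is a monomial up to sign, and in case (b) we have Lemma~\ref{graph}. In both cases \eqref{face} gives $\Mah_v(P_{\lambda_0})\ge c_0n$. Applying \eqref{face} again, we find
\begin{equation}
\sum_j\Mah_v(\Delta_j)\ge\sum_j\Mah_v(\Delta^0_j)\ge\nu\Mah_v(P_{\lambda_0})\ge c_0[\Gamma_0:N].
\label{bound}
\end{equation}

\smallskip
\textbf{Specialization.} For $q$ a power of $p$, let
$$
N_q=\{\gamma\in N\mid r(\gamma)\in[H_N,H_N]H_N^q\ \text{ and }\ \theta(\gamma)\in q\bbZ\}.
$$
This is a normal subgroup of $\Gamma_0$ of $p$-power index. Let $X_q$ be the group of points $\xi=(z,y)$ whose coordinates are $q$th roots of unity. The specializations of \eqref{character} at these points have common kernel $N_q$, so they give every character of $N/N_q$ equally often.

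Let $U_\xi$ be the specialization of $U$, and let $\delta_{j,\xi}$ be the determinant of $1-tT$ on $H_j(U_\xi\otimes_{\bbQ\Gamma_0}F)$. Decomposing $\Qbar\otimes F_{N_q}$ according to the characters of $N/N_q$ gives
\begin{equation}
\frac{\Mah_v(\delta_j^{N_q})}{[N:N_q]}=\frac1{|X_q|}\sum_{\xi\in X_q}\Mah_v(\delta_{j,\xi}).
\label{average}
\end{equation}
All the terms are non-negative, and $\delta_{j,\xi}=\Delta_j(\xi,t)$ for $\xi$ outside a fixed hypersurface. Such a hypersurface contains a proportion $O(1/q)$ of $X_q$.

If $v$ is archimedean, the function $\xi\mapsto\Mah_v(\Delta_j(\xi,t))$ is continuous on the unit torus, being the sum of $\log^+|\cdot|$ over the reciprocal roots. Its averages over $X_q$ therefore converge to $\Mah_v(\Delta_j)$. If $v$ is not archimedean, this function equals $\Mah_v(\Delta_j)$ unless the reduction of $\xi$ lies on a fixed hypersurface over the residue field. Reduction is injective on $X_q$ by our choice of $p$, so this again excludes a proportion $O(1/q)$.

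In both cases, the lower limit of \eqref{average} as $q\to\infty$ is at least $\Mah_v(\Delta_j)$. By \eqref{bound}, we can take $N'=N_q$ with $q$ large.
\end{proof}

\section{Exponential growth of torsion}\label{s.growth}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\Gamma$ is finite, take all the $\Gamma_i$ to be trivial. The $L^2$-torsion over the trivial group is $\sum_j(-1)^j\log|H_j(C)|$, so $\tor(C,\{1\})>0$.

Suppose then that $\Gamma$ is infinite and satisfies the conclusions of Lemma~\ref{reduction}. We claim that there are $\Gamma_0$ of finite index and $c>0$ such that, for all but finitely many $p$, every normal subgroup $N$ of $p$-power index in $\Gamma_0$ contains another such subgroup $N'$ with
\begin{equation}
\sum_j\Mah(A_j^{N'})\ge2c\,[\Gamma_0:N'].
\label{claim}
\end{equation}
If $\sum_j(-1)^j\cE(T_j)\ne0$, this follows from Proposition~\ref{lower} and the inequality of Lemma~\ref{cyclic}.

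Otherwise, Lemma~\ref{unit} gives $\log\FK W=\rho^{(2)}(C)\ne0$. Take $\Gamma_0=\Gamma$ and a residual chain $(N_k)$ of subgroups of $p$-power index contained in $N$. Since $W$ is invertible over $\bbQ\Gamma$, the spectra of $W^*W$ and of all the $W_{N_k}^*W_{N_k}$ lie in a fixed compact subset of $(0,\infty)$. For any polynomial in $W^*W$, its trace at level $k$ divided by $[\Gamma:N_k]$ is eventually equal to its von Neumann trace. Approximating the logarithm uniformly by polynomials, we get
$$
\lim_{k\to\infty}\frac{\log|\det W_{N_k}|}{[\Gamma:N_k]}=\rho^{(2)}(C).
$$
By Lemma~\ref{unit}, \eqref{claim} then holds with $c=|\rho^{(2)}(C)|/4$ and $N'=N_k$ for $k$ large.

Given $N'$ satisfying \eqref{claim}, the subgroups $N'(k)$ of Lemma~\ref{cyclic} are normal in $\Gamma_0$ and have index $p^k$ in $N'$. By that lemma,
$$
\tor(C,N'(k))\ge c\,[\Gamma_0:N'(k)]\qquad\text{for $k$ large.}
$$
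Finally, fix a residual chain $(\Gamma'_i)$ of subgroups of $p$-power index in $\Gamma_0$. Having constructed $\Gamma_{i-1}$, apply the above to $N=\Gamma_{i-1}\cap\Gamma_i'$ and let $\Gamma_i=N'(k)$ with $k$ large. This is the required chain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mfd}]
Let $C$ be the cellular complex of the universal cover of $M$. It is $L^2$-acyclic by \cite{Dodziuk}. Its $L^2$-torsion agrees with the analytic $L^2$-torsion \cite{BFKM}, which is a non-zero multiple of the volume \cite{HessSchick}. Apply Theorem~\ref{main} and let $M_i$ be the cover corresponding to $\Gamma_i$. The injectivity radii tend to infinity because the chain is residual. After passing to a subsequence, the largest term of $\tor(C,\Gamma_i)$ always occurs in the same degree $j$.
\end{proof}

For a complex with two terms there is no alternating sum, and Theorem~\ref{main} becomes a characterization.

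\begin{corollary}\label{matrix}
Let $\Gamma$ be a cubulated hyperbolic group and let $A$ be a $k\times k$ matrix over $\bbZ\Gamma$ that is injective on $\ell^2(\Gamma)^k$. Then $\FK A>1$ if and only if some subgroup of finite index in $\Gamma$ has a residual chain $(\Gamma_i)$ with
$$
\liminf_{i\to\infty}\frac{\log|(\coker A_{\Gamma_i})_{\tors}|}{[\Gamma:\Gamma_i]}>0 .
$$
\end{corollary}

\begin{proof}
If $\FK A>1$, apply Theorem~\ref{main} to the complex whose only differential is $A$, noting that the kernel of $A_{\Gamma_i}$ is torsion-free. Conversely, the order of the torsion in the cokernel of an integer matrix is at most the product of its non-zero singular values. Along a residual chain, the upper limit of the logarithm of this product divided by $[\Gamma:\Gamma_i]$ is at most $\log\FK A$, by \cite[Theorem~3.4]{Luck94}.
\end{proof}

\end{document}
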